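# Diffusion to Collision near an Eccentric Planet in the Planar Three Body Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two small bodies which move around the Sun on nearby, non-intersecting ellipses. One of them may be massless. In the circular restricted problem the Jacobi integral keeps most such pairs apart forever. We show that for every eccentricity $0<e<1$ the opposite is true. If the initial separation is a large number of Hill radii and the masses are sufficiently small, then all orbits, except a set of arbitrarily small relative Lebesgue measure, pass within any prescribed fraction of a Hill radius of collision. On the way, the orbital elements follow an explicit nondegenerate diffusion process. The proofs use no numerical computation.

## 1. Introduction

In the planar restricted circular three body problem a massless particle is attracted by the Sun and by a planet of mass $\mu$ on a circular orbit. The natural length near the planet is $\mu^{1/3}$, which we call the Hill unit. If the energy of the particle is below that of the libration points, a zero velocity curve separates it from the planet for all time. This is known as Hill stability. When the orbit of the planet has eccentricity $e>0$, the energy is no longer conserved. Arnold [1] conjectured that small changes of this kind accumulate in the three body problem, and Chirikov [7] predicted that they accumulate as a diffusion process.

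Capiński and Zgliczyński [6] constructed transition chains near a libration point, for a sequence of masses and under numerically tested hypotheses. Their drift tends to zero with $e$. A drift independent of $e$ was obtained with numerical verification in [5, 12], and by a computer assisted proof in [3]. The full three body problem is treated in [4]. Analytic proofs for nearly parabolic orbits are given in [8, 14]. Stochastic limits were obtained by Capiński and Gidea [3] and, under numerically tested hypotheses, by Guardia, Kaloshin, Martín and Roldan [13].

The orbits in these works shadow chosen homoclinic connections, and so they are exceptional. The sets of initial conditions in [3] have measure tending to zero with the perturbation, and the measures in [13] are singular. Here we ask what happens to *most* orbits. We let the Sun have mass 1 and the two small bodies have masses $m_1,m_2\ge0$, with $m_1+m_2=\mu$. The restricted elliptic problem is the case $m_2=0$. The first body starts on an ellipse with semimajor axis $a_1=1$ and eccentricity $e$. Our main result follows; Theorem 17 gives the uniform version.

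**Theorem 1.** *Fix $e\in(0,1)$ and $r>0$. Consider the initial conditions of the second body for which it revolves in the same direction as the first, the two ellipses are disjoint, and $|a_2-a_1|\le R\mu^{1/3}$. Let $P(R,T,\mu)$ be the proportion of them, in Lebesgue measure, for which the distance between the two bodies drops below $r\mu^{1/3}$ before time $T\mu^{-1/3}$. Then*
$$\lim_{R\to\infty}\ \lim_{T\to\infty}\ \liminf_{\mu\to0}P(R,T,\mu)=1 .$$

A planet of fixed density has radius proportional to $\mu^{1/3}$, so these approaches are physical collisions. In the circular restricted problem, asymptotically at least three quarters of the same initial conditions are Hill stable (Remark 3). Thus any eccentricity, however small, carries most orbits across a gap which is arbitrarily wide in Hill units. The second result, stated precisely as Theorem 15, describes how they travel.

**Theorem 2.** *Fix $e\in(0,1)$ and take absolutely continuous initial data at a separation of order $R$ Hill units, in the region where the secular motion does not lead to crossing. Let $\mu\to0$ and then $R\to\infty$. On the scale of $R^6$ conjunctions, the difference of the semimajor axes and the secular energy, suitably normalized, converge in law to a two dimensional elliptic diffusion. Its coefficients are averages of Melnikov integrals.*

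Two limitations should be noted. We fix $e$ and then take $\mu$ small, which is the opposite order to [3, 6, 13]. Also, the drift is large in Hill units but small in the original ones. It takes place inside the zone of overlapping resonances [18, 20], and not among KAM tori of large measure.

Describing close orbits by a map from one conjunction to the next is classical in astronomy [11, 15], where successive phases are often assumed to be independent. We prove this independence with the standard pair method of Dolgopyat [9], in the spirit of its use for the standard map in [2]. This gives a Markov chain. We then show that nothing replaces the Jacobi integral when $e>0$. For this we continue a Melnikov integral to a complex collision with the Sun, following Poincaré's idea of studying pinched contours [17]. Finally, the steps of the chain become singular as the ellipses approach tangency. We pass through this region by an energy estimate and a maximum principle.

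Section 2 introduces the coordinates and the elliptic Hill problem. Section 3 constructs its scattering map, and Section 4 proves the nondegeneracy of the Melnikov vector. The Markov chain is derived in Section 5 and its diffusion limit in Section 6. Theorem 1 is proved in Section 7.

## 2. Preliminaries

We fix $e\in(0,1)$ and put $b=\sqrt{1-e^2}$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$. Positive constants $c,C$ may depend on $e$.

### 2.1. The Three Body Problem in Hill's Coordinates

The heliocentric positions satisfy
$$\ddot q_i=-\frac{q_i}{|q_i|^3}+m_j\frac{q_j-q_i}{|q_j-q_i|^3}-m_1\frac{q_1}{|q_1|^3}-m_2\frac{q_2}{|q_2|^3},\qquad\{i,j\}=\{1,2\}. \tag{1}$$
Let $(\lambda,Z)\in\mathbb T\times\mathbb R^3$ be the canonical Poincaré elements of $\ddot q=-q/|q|^3$. Here $\lambda$ is the mean longitude, the first component of $Z$ is its conjugate $\sqrt a$, and the other two components form a conjugate pair. Let $Z_*$ be the ellipse with $a=1$, eccentricity $e$ and perihelion at longitude zero. Writing $q=q(\lambda,Z)$, we put
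$$Q(\theta)=q(\theta,Z_*),\qquad L(\theta)=\partial_Zq(\theta,Z_*).$$

Let $\varepsilon=\mu^{1/3}$. We introduce $\theta$, $y$, $x=(p,z)\in\mathbb R\times\mathbb R^2$ and $\bar x$ by
$$\theta=\lambda_1,\quad \lambda_2-\lambda_1=\varepsilon y,\quad Z_2-Z_1=\varepsilon x,\quad \frac{m_1Z_1+m_2Z_2}{\mu}=Z_*+\varepsilon\bar x. \tag{2}$$
The variable $y$ is defined modulo $\ell=2\pi/\varepsilon$, and we write $\|y\|=\operatorname{dist}(y,\ell\mathbb Z)$. With $\rho_\varepsilon=(q_2-q_1)/\varepsilon$, the perturbing accelerations in (1) are $\pm\varepsilon(m_j/\mu)\rho_\varepsilon/|\rho_\varepsilon|^3$ plus smooth terms of size $\varepsilon^3$. Taking $\theta$ as time and $v=(x,\bar x)$, variation of constants gives
$$y'=\Omega_\varepsilon(v)+G_0(\theta,y,v),\qquad v'=G_1(\theta,y,v), \tag{3}$$
where $\Omega_\varepsilon=\varepsilon^{-1}((a_1/a_2)^{3/2}-1)=-3p+O(\varepsilon)$.

Let $v$ be bounded and $\|y\|$ large. Then $|\rho_\varepsilon|\ge c\|y\|$ and $\varepsilon\le\pi/\|y\|$. A derivative of $\rho_\varepsilon$ containing $j$ differentiations in $y$ is $O(\|y\|^{1-j})$. Hence, uniformly in the masses,
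$$\partial_y^j\partial^\alpha_{\theta,v}G_i=O(\|y\|^{-2-j}). \tag{4}$$

### 2.2. The Elliptic Hill Problem

For bounded $y$, away from collision, system (3) converges with all derivatives as $\varepsilon\to0$. In the limit $\bar x$ is constant, and $(y,x)$ follows the Hamiltonian
$$K=-\frac32p^2-\frac{\kappa}{|\rho|},\qquad\rho=yQ'(\theta)+L(\theta)x, \tag{5}$$
with $\kappa=1$. Equivalently, $\rho$ solves Kepler's equation of motion linearized along $Q$, with the added force $-\kappa\rho/|\rho|^3$. Dividing $(y,x)$ by $R$ replaces $\kappa$ by $\kappa R^{-3}$.

The solutions for $\kappa=0$ are called *free*. They form a four dimensional symplectic vector space $\mathcal V$. Those with $p=0$ are periodic, and the others are
$$\rho^0(\theta)=-3p(\theta-\tau)Q'(\theta)+L(\theta)x .$$
We write $\langle\cdot\rangle$ for the average over the phase $\tau\in\mathbb T$.

Let $E$ be the eccentric anomaly, and let $r_1=1-e\cos E$ and $r_2=1+e\cos E$ be the distances to the two foci. Then
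$$\theta=E-e\sin E,\qquad Q=(\cos E-e,\ b\sin E),\qquad|Q'|^2=r_2/r_1 .$$
The vector $x$ is linearly equivalent to the pair $(\delta a,\delta o)$ of variations of the semimajor axis and of the centre of the ellipse, and $\delta a=2p$. We put
$$\xi=\frac{\delta o}{\delta a}=\Big(-e-\frac{\delta e}{\delta a},\ -e\frac{\delta\varpi}{\delta a}\Big),$$
where $\varpi$ is the longitude of perihelion. Let $n(\theta)$ be the outer unit normal of the ellipse. Differentiating its equation $|q|+|q-2o|=2a$ gives
$$N(\theta,x):=n\cdot\rho^0=\frac{2p\sqrt{r_1r_2}}{b}(1+\xi\cdot\hat u),\qquad \hat u=\frac{(\cos E+e,\ b\sin E)}{r_2}. \tag{6}$$
The vector $\hat u$ goes once around the unit circle, with nonzero speed.

Two ellipses with a common focus are disjoint exactly when $|o_2-o_1|<|a_2-a_1|$. In the limit this condition becomes $x\in\pm\mathcal C$, where
$$\mathcal C=\{p>0,\ |\xi|<1\}.$$
Replacing $\varepsilon$ by $-\varepsilon$ in (2) exchanges the two cones and leaves (3)–(5) unchanged in form. We therefore treat only $\mathcal C$. On it we define the *gap*
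$$d(x)=\min_\theta N(\theta,x)\asymp p(1-|\xi|).$$

**Remark 3.** In the circular restricted problem, far from conjunction, the energy in the rotating frame is $-\frac32+2\varepsilon^2p^2(|\xi|^2-\frac34)+o(\varepsilon^2)$. For fixed $|\xi|^2<3/4$ and large $|p|$, the zero velocity curve keeps the particle at a distance of order $\varepsilon|p|$ from the orbit of the planet. Hence Theorem 1 is false for $e=0$.

### 2.3. The Melnikov Vector

For a free solution with $p>0$, let $m=\min|\rho^0|$, attained at $\theta_*$. If $m>0$ we define, integrating along this solution,
$$I(x,\tau)=\int_{\mathbb R}\frac{d\theta}{|\rho^0|^2},\qquad X(x,\tau)=(X_p,X_z)=\int_{\mathbb R}\Big\{x,-\frac1{|\rho|}\Big\}\,d\theta .$$
A covector $\nu$ on $\mathbb R^3$ is a linear function on $\mathcal V$. Its Hamiltonian vector $u_\nu\in\mathcal V$ is a periodic free solution and, up to a fixed sign,
$$\nu\cdot X=\int_{\mathbb R}\frac{\rho^0\cdot u_\nu}{|\rho^0|^3}\,d\theta. \tag{7}$$
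For $\nu=dp$ we have $u_\nu=\pm Q'$.

**Lemma 4.** *For $x\in\overline{\mathcal C}$ with $\frac14\le p\le4$ we have $|\rho^0(\theta)|\ge c(m+|\theta-\theta_*|)$. If moreover $x\in\mathcal C$, then*
$$I\asymp 1/m\le1/d,\qquad\langle I\rangle\le Cd^{-1/2}.$$

**Proof.** By (6), the zeros of $\rho^0$ lie in a single class modulo $2\pi$. Since $\rho^0(\theta+2\pi)-\rho^0(\theta)=-6\pi pQ'(\theta)\ne0$, there is at most one zero. It is simple, because $\rho^0$ solves a linear second order equation. For $\tau\in[0,2\pi]$ our solutions form a compact family with uniform linear growth. This gives the lower bound, and $I\asymp1/m$ follows. Unfolding the average over $\tau$, we get
$$\langle I\rangle=\frac1{2\pi}\int_0^{2\pi}d\theta\int_{\mathbb R}\frac{d\tau}{|\rho^0|^2}=\int_0^{2\pi}\frac{d\theta}{6p|Q'|N}\le C(1-|\xi|)^{-1/2}.\qquad\blacksquare$$

**Lemma 5.** *(i) For $x\in\mathcal C$ with $\frac14\le p\le4$ we have $X_p^2\le CI$.*

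*(ii) For each nonzero $x\in\partial\mathcal C$ there is a $\tau$ with $m>0$ for which $X(x,\tau)$ is transversal to $\partial\mathcal C$.*

**Proof.** Let $m$ be small and $t=\theta-\theta_*$, and let $\rho_*,\rho_*'$ be the position and velocity at $\theta_*$. They are orthogonal, $|\rho'_*|\ge c$, and $\rho^0=\rho_*+t\rho_*'+O(t^2(m+|t|))$ for $|t|\le1$. Comparing with the integral along a straight line, we get for a smooth periodic $u$
$$\int\frac{\rho^0\cdot u}{|\rho^0|^3}\,d\theta=\frac{2\rho_*\cdot u(\theta_*)}{m^2|\rho'_*|}+O\Big(\log\frac1m\Big). \tag{8}$$

(i) Since $N\ge0$, at $\theta_*$ we have $|N'|^2\le CN\le Cm$. Thus the lines spanned by $\rho'_*$ and $Q'(\theta_*)$ make an angle $O(\sqrt m)$. Formula (8) with $u=Q'$ gives $X_p=O(m^{-1/2})$.

(ii) Let $N(\theta_0,x)=0$. The conormal of $\partial\mathcal C$ at $x$ is $\nu(\rho)=n(\theta_0)\cdot\rho(\theta_0)$, so $u_\nu(\theta_0)=0$ and $u_\nu'(\theta_0)=\pm n(\theta_0)$. For one phase, $\rho^0$ vanishes at $\theta_0$. Its velocity there is parallel to $Q'(\theta_0)$, because $N'(\theta_0)=0$. Shift this phase by a small $s\neq0$. Then $0<m=O(s^2)$, $|\theta_*-\theta_0|\asymp|s|$, and $\rho_*/m$ is close to $\pm n(\theta_0)$. By (8), $|\nu\cdot X|\ge cm^{-1/2}-C\log(1/m)>0$. ∎

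## 3. The scattering map

The interaction has long range, so the asymptotic phase needs a logarithmic correction, as in Coulomb scattering [10]. Let $k$ be the mean of $1/|Q'(\theta)|$, and let $\beta$ be the odd periodic primitive of $1/|Q'|-k$. For large $|y|$ put
$$\hat p=p+\frac{\kappa k}{3p|y|}+\frac{\kappa\beta(\theta)\operatorname{sgn}y}{y^2},\qquad \hat y=y+\frac{\kappa k\operatorname{sgn}y}{3\hat p^2}\log\frac{|y|}{3\hat p},\qquad\hat\tau=\theta+\frac{\hat y}{3\hat p}. \tag{9}$$

**Lemma 6.** *For each $(x,\tau)$ with $p>0$ there is a unique solution of (5), defined for large negative $\theta$, along which $(\hat p,z,\hat\tau)\to(x,\tau)$ as $\theta\to-\infty$. The difference is $O(\kappa/|\theta|)$. It is holomorphic in the data, on a complex neighbourhood of any compact set, and in $|\kappa|\le1$. The same holds as $\theta\to+\infty$.*

**Proof.** From (5),
$$p'=-\frac{\kappa\operatorname{sgn}y}{|Q'|y^2}+O(\kappa|y|^{-3}),\qquad z'=O(\kappa y^{-2}),\qquad y'=-3p+O(\kappa y^{-2}).$$
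Differentiating (9) gives $\hat p'=O(\kappa|y|^{-3})$ and $\hat y'=-3\hat p+O(\kappa y^{-2})$, and hence $\hat\tau'=O(\kappa y^{-2})$. These bounds persist for $y$ in narrow complex sectors around the real axis, where $|y|$ means $\pm y$ and $|\rho|$ means $(\rho\cdot\rho)^{1/2}$.

For large real $|\theta|$ we can invert (9), with $y=-3\hat p(\theta-\hat\tau)+O(\kappa\log|\theta|)$. In the variables $(\hat p,z,\hat\tau)$ the vector field is therefore holomorphic and $O(\kappa\theta^{-2})$. By Cauchy's estimates so is its derivative, and the flow extends to $\theta=\pm\infty$. ∎

The *scattering map* $\sigma_\kappa(x,\tau)=(x_+,\tau_+)$ takes the incoming data of a solution to its outgoing data. It is analytic and commutes with $\tau\mapsto\tau+2\pi$. On compact sets where $p,m>0$ it is defined for small $\kappa$, with $\sigma_0=\mathrm{id}$ and
$$x_+=x+\kappa X+\kappa^2X_2+O(\kappa^3). \tag{10}$$
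At fixed $\theta$ we have $dy\wedge dp=(1+O(1/\theta))\,3\hat p\,d\hat\tau\wedge d\hat p$. Thus $\sigma_\kappa$ preserves the form $3p\,d\tau\wedge dp+dz_1\wedge dz_2$ and the measure $dV\,d\tau$, where $dV=p\,dp\,dz$.

Define $\mathcal P_\kappa f(x)=\langle f(x_+)\rangle$. Its adjoint $\mathcal P_\kappa^*$ with respect to $dV$ is obtained by using $\sigma_\kappa^{-1}$. Let $\iota$ be the reflection $\xi_2\mapsto-\xi_2$. The system is reversible under $(\theta,y,x)\mapsto(-\theta,-y,\iota x)$, which changes the sign of $\hat\tau$. Hence
$$\mathcal P^*_\kappa=\iota\,\mathcal P_\kappa\,\iota. \tag{11}$$

We need estimates which remain valid close to $\partial\mathcal C$.

**Lemma 7.** *Let $x\in\mathcal C$ and $\frac14\le p\le4$. For complex $|\kappa|\le cd^{3/2}$ the solution with incoming data $(x,\tau)$ exists for all $\theta$ and satisfies $|\rho-\rho^0|\le\frac1{10}|\rho^0|$. The limit $x_+$ is holomorphic in $\kappa$, and $|x_+-x|\le C|\kappa|I$.*

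**Proof.** Put $t=\theta-\theta_*$. As long as the inequality for $\rho$ holds, the force is $O(\kappa|\rho^0|^{-2})$. For $t\le-1$, Lemma 6 and Gronwall's inequality give $|\rho-\rho^0|\le C|\kappa||t|$, and the derivative of $\rho-\rho^0$ at $t=-1$ is $O(\kappa)$. For $|t|\le1$, the second order equation and Lemma 4 give
$$|\rho-\rho^0|\le C|\kappa|\Big(1+\int_{-1}^t\frac{(t-s)\,ds}{(m+|s|)^2}\Big)\le C|\kappa|m^{-3/2}(m+|t|).$$
For $t\ge1$, Hamilton's equations show that $x$ has changed by $O(\kappa I)$, and that $y$ differs from its free value by $O(\kappa It)$. In all three ranges $|\rho-\rho^0|\le C|\kappa|d^{-3/2}|\rho^0|$, so the inequality never fails if $c$ is small. The convergence $x(\theta)\to x_+$ is uniform in $\kappa$. For real $\kappa$ the variable $\hat\tau$ also converges, since $\hat\tau'=O(y^{-2})$. ∎

**Lemma 8.** *Let $\chi$ be a smooth function of $p$. For $x$ as in Lemma 7 and $0<\kappa\le cd^2$,*
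$$\langle(p_+-p)^2\rangle\le C\kappa^2d^{-1/2},\qquad|\mathcal P_\kappa\chi-\mathcal P^*_\kappa\chi|\le C_\chi\kappa^3d^{-7/2}.$$

**Proof.** By Lemma 7 and Cauchy's estimates, the remainders in (10) after the first and second order terms are $O(\kappa^2d^{-3/2}I)$ and $O(\kappa^3d^{-3}I)$. With Lemma 5(i) and $I\le C/d$, this gives $(p_+-p)^2\le C\kappa^2I$. It also shows that $\chi(p_+)$ differs from its second order Taylor polynomial in $\kappa$ by $O(\kappa^3d^{-3}I)$. By reversibility the same holds for $\sigma_\kappa^{-1}$. In view of Lemma 4, it remains to show that the two polynomials have the same average.

Write $\sigma_\kappa=\exp(\kappa W_1+\kappa^2W_2)+O(\kappa^3)$, where the $W_i$ are symplectic vector fields on $\mathcal C\times\mathbb T$. The difference of the polynomials is $2\chi'(p)(\kappa W_1p+\kappa^2W_2p)$. Up to a constant factor, $p\langle W_ip\rangle$ is the period over $\{x\}\times\mathbb T$ of the closed one-form dual to $W_i$. It is therefore independent of $x$. By scaling it is homogeneous of degree $2-3i\neq0$, so it vanishes. ∎

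In particular $\langle X_p\rangle=0$. Returning to $\kappa=1$ by scaling, we see that $\sigma=\sigma_1$ is defined on $D_0\times\mathbb T$, where $D_0=\{x\in\mathcal C:pd^2>C_0\}$ and $C_0$ is large. There
$$|x_+-x|\le\frac C{pd},\qquad\langle|x_+-x|\rangle\le Cp^{-3/2}d^{-1/2}. \tag{12}$$
We take $C_0$ so large that $y'<0$ along these solutions, and that one step changes $p$ and $d$ by at most ten percent. The set $D_0$ is connected.

## 4. Nondegeneracy of the Melnikov vector

For $e=0$, the differential of the Jacobi integral annihilates $X(x,\tau)$ for all $\tau$. We now show that for $e>0$ there is only one candidate for such a covector. Let
$$\nu_0=\tfrac b2\,\delta a-\tfrac eb\,\delta e$$
be the variation of the angular momentum. Its Hamiltonian vector is the infinitesimal rotation $Q^\perp$.

**Proposition 9.** *Let $x\in\mathcal C$ with $\xi_1>-2e/(1+e^2)$. If $\nu\cdot X(x,\tau)=0$ for all $\tau$, then $\nu$ is a multiple of $\nu_0$.*

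**Proof.** *Step 1: the integrand.* Let $T_0$ be the time of perihelion. Varying a Kepler orbit at fixed eccentric anomaly, we write every free solution as $\rho=U-\vartheta Q'$, where
$$U=\delta a\,Q-\delta e\,\big(1,\tfrac eb\sin E\big)+\delta\varpi\,Q^\perp,\qquad\vartheta=\delta T_0+\tfrac32\delta a\,\theta-\delta e\sin E .$$
For $f\in\mathbb C^2$ put $f^\pm=f_1\pm if_2$. Let $U,\vartheta$ belong to the free solution with data $(x,0)$. The solution with data $(x,\tau)$ then satisfies
$$(\rho^0)^\pm=3p\,(Q')^\pm(\tau-\zeta_\pm),\qquad\zeta_\pm=\frac1{3p}\Big(\vartheta-\frac{r_1U^\pm}{\partial_EQ^\pm}\Big).$$
Each $\zeta_\pm(E)-E$ is a rational function of $\exp(iE)$. Using (6), we find
$$\Delta:=\rho^0\cdot\rho^0=9p^2\frac{r_2}{r_1}(\tau-\zeta_+)(\tau-\zeta_-),\qquad\zeta_+-\zeta_-=\frac{4i}{3b}\,r_1(1+\xi\cdot\hat u). \tag{13}$$
By (7), our assumption says that the integral of
$$\omega=(\rho^0\cdot u_\nu)\,\Delta^{-3/2}\,r_1\,dE$$
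over the real line vanishes for all real $\tau$.

The singular points of $\omega$ are of two kinds. The *moving* ones are the roots of $\zeta_\pm(E)=\tau$. The *fixed* ones are the zeros of $r_1$ and, only when $\xi=0$, the zeros of $r_2$. Indeed, if $\xi\ne0$, then (13) shows that one of $\zeta_\pm$ has a pole at each zero of $r_2$.

*Step 2: the complex collision with the Sun.* Let $E_0=i\operatorname{artanh}b$, so that $\cos E_0=1/e$ and $\sin E_0=ib/e$. The zeros of $r_1$ are $\pm E_0+2\pi\mathbb Z$. At $E_0$ the functions $r_1$, $Q^+$, $\partial_EQ^+$ and $U^+$ vanish, while $\partial_EQ^-\neq0$ and
$$\partial_Er_1=ib,\qquad\partial_E^2Q^+=-e,\qquad\partial_EU^+=-i\,\delta e/b,\qquad\partial_E\vartheta=-\delta e/e .$$
Consequently
$$\zeta_+(E_0)=\zeta_-(E_0)=\tau_0:=\frac{\vartheta(E_0)}{3p},\qquad\partial_E\zeta_+(E_0)=0. \tag{14}$$

The assumption on $\xi_1$ has two consequences. First, $\operatorname{Re}(1+\xi\cdot\hat u(E_0))=1+\xi_1(1+e^2)/(2e)>0$, so $\partial_E\zeta_-(E_0)\neq0$ by (13). Second,
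$$\frac{\delta e}{e\,\delta a}<\frac{b^2}{2-b^2}=\sum_{n\ge1}\frac{b^{2n}}{2^n}\le\sum_{n\ge1}\frac{3b^{2n}}{4n+2}=\frac{3}{2b}(\operatorname{artanh}b-b),$$
which says that $\operatorname{Im}\tau_0>0$. At $-E_0$ both functions $\zeta_\pm$ equal $\bar\tau_0$. Therefore $E_0$ is the only zero of $r_1$ at which they take the value $\tau_0$.

*Step 3: continuation.* Call $\tau$ exceptional if two singular points coincide. There are finitely many such values modulo $2\pi$. The derivatives $\partial_E\zeta_\pm$ are rational in $\exp(iE)$ and tend to $1$ or $\infty$ as $\operatorname{Im}E\to\pm\infty$. Hence, along a compact path of nonexceptional values, the moving points have uniformly bounded speed. Their trajectories in space-time are disjoint and locally finite, and only finitely many meet the real line. An isotopy supported near these trajectories deforms a compact part of the real line and produces a contour $\gamma$. This continues the integral analytically, so $\int_\gamma\omega=0$ along every such path.

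The function $\zeta_-$ takes real values in the lower half plane. If $\xi\ne0$, this is because it has a pole at $\pi-E_0$. If $\xi=0$, then up to a real constant
$$\tfrac32\zeta_-=\tfrac32E-\tfrac e2\sin E-\tfrac ib(1-e\cos E).$$
The coefficient of $\exp(iE)$ is nonzero, so $\operatorname{Im}\zeta_-$ changes sign in the lower half plane.

Choose a point of the lower half plane where $\zeta_-$ is real and nonexceptional. Join it to $E_0$ by a path on which, apart from its end, $\zeta_-$ is finite and nonexceptional. Continue the integral along the image of this path under $\zeta_-$. For $\tau$ near $\tau_0$, the point $E_0$ and the nearby root of $\zeta_-=\tau$ then lie on *opposite sides* of $\gamma$.

*Step 4: monodromy.* Put $t=\tau-\tau_0$. As $t\to0$, singular points merge at finitely many places. Surround these places by small fixed circles $\Gamma_i$.

Consider a place other than $E_0$. There the singular points form, to leading order, a regular $j$-gon of size $|t|^{1/j}$ with $j\geq1$, together with at most one further point at distance $O(t)$ from its centre. To see this, note that $r_2(1+\xi\cdot\hat u)$ is a positive trigonometric polynomial of degree at most one, so its complex zeros are simple. By (13), at a point where $\zeta_+=\zeta_-$ at most one of the two functions is critical. At a fixed singular point with $r_2=0$ the two functions have different values.

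At $E_0$ the roots of $\zeta_+=\tau$ form a $j_0$-gon, with $j_0\ge2$ by (14). Near its centre lies the pair from Step 3, whose size is of order $|t|$. Let $\alpha$ be a circle of radius $C|t|$ enclosing only this pair.

Now let $t$ make $h$ turns around zero, where $h$ is divisible by all the numbers $2j$ and by $2j_0$. Each polygon makes $h/j$ full turns, and the pair makes $h-h/j_0\neq0$ additional turns. Thus $\gamma$ changes by even powers of the Dehn twists along the $\Gamma_i$, and by a nonzero power of the twist along $\alpha$.

If $\sqrt\Delta$ changes sign along $\Gamma_i$, an even twist does not affect the integral. Otherwise it adds a multiple of $\oint_{\Gamma_i}\omega$, which is holomorphic at $t=0$. Under one twist along $\alpha$, each passage of $\gamma$ through the disc bounded by $\alpha$ contributes $\pm2\oint_\alpha\omega$ if it separates the pair, and zero if it does not. By Step 3 the number of separating passages is odd, so the contributions do not cancel. The integral over $\gamma$ vanishes both before and after the turns. We conclude that $\oint_\alpha\omega$ is holomorphic at $t=0$.

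*Step 5: the period.* Substitute $E=E_0+t\eta$. By (13) and (14),
$$\oint_\alpha\frac{d\theta}{\sqrt\Delta}=t^{3/2}H,\qquad H\big|_{t=0}=\mathrm{const}\oint\frac{\eta^{3/2}\,d\eta}{\sqrt{1-\eta\,\partial_E\zeta_-(E_0)}}\neq0,$$
the last integral being a nonzero multiple of the Beta value $B(\frac52,\frac12)$. This formula holds for all nearby complex free solutions $\rho$, with $t=-\vartheta_\rho(E_0)/(3p)$ and with $H$ holomorphic in $\rho$. Differentiating in the direction $u=u_\nu$ gives
$$\oint_\alpha\omega=\frac{\vartheta_u(E_0)}{2p}\,H\,t^{1/2}+O(t^{3/2}).$$
By Step 4, $\vartheta_u(E_0)=0$. Since $u$ has $\delta a=0$, this reads $\delta T_0-i(b/e)\,\delta e=0$. So $u$ has $\delta T_0=\delta e=0$, and it is a multiple of $Q^\perp$. ∎

Taking $\nu=dp$, we see that $X_p$ is not identically zero. Its mean is zero, so $\partial_\tau X_p\not\equiv0$. By (10), scaling and analyticity, the map $\sigma$ satisfies
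$$\partial_\tau p_+\neq0\quad\text{almost everywhere on }D_0\times\mathbb T. \tag{15}$$

## 5. From conjunctions to a Markov chain

We return to the three body problem (3). Fix a large $Y$. As coordinates on the section $\Sigma^-=\{y=Y\}$ we use $\bar x$ and the incoming data of the solution of (5) through the given point. On $\Sigma^+=\{y=-Y\}$ we use $\bar x$ and the outgoing data. By Lemma 6, on compact sets the variation of these data along a vector tangent to the section is
$$\delta(\hat p,z,\hat\tau)+O(Y^{-1})\,|\delta(\hat p,z,\hat\tau)|+O(Y^{-2})\,|\delta\theta|. \tag{16}$$
By (9),
$$\delta\hat p=(1+O(Y^{-1}))\,\delta p+O(Y^{-2})\,\delta\theta,\qquad\delta\hat\tau=\delta\theta+O(Y)\,\delta\hat p. \tag{17}$$

**Lemma 10.** *Let $Y$ be large and $\ell\ge Y^2$. Consider a solution of (3) starting at $y=-s_0$, where $Y\le s_0\le\ell-Y$ and $v$ lies in a compact subset of $\{p>0\}$. Take a tangent vector with $\delta y=0$, $|\delta v|\le1$ and $|\delta\theta|\le Y$. Then the solution reaches $\Sigma^-$ in time $O(\ell)$, with $v$ changed by $O(1/Y)$. In the coordinates of $\Sigma^-$, the image of the vector has components*
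$$\delta\tau=-(\ell-s_0)\frac{\delta p}{3p^2}+O(\ell/Y),\qquad\delta(x,\bar x)=O(\ell/Y),$$
*where $p$ and $\delta p$ are the initial values.*

**Proof.** Use $s=-y$ as the independent variable. By (4) we have $dv/ds=O(\|s\|^{-2})$, which gives the first assertion. Let $A_0=-1/\Omega_\varepsilon=1/(3p)+O(\varepsilon)$. Define $\tilde v$ by subtracting from $v$ the product of $A_0^{-1}$ and the zero mean $\theta$-primitive of the oscillating part of $dv/ds$. Then $\tilde v=v+O(\|s\|^{-2})$ and
$$\frac{d\tilde v}{ds}=\bar G(s,\tilde v)+O(\|s\|^{-3}),\qquad\frac{d\theta}{ds}=A_0(\tilde v)+O(\|s\|^{-2}),$$
where $\bar G=O(\|s\|^{-2})$ does not depend on $\theta$. The same bounds hold for derivatives in $(\theta,\tilde v)$.

Put $B=1+\sup|\delta\theta(s)|/s$, the supremum being taken over $[s_0,\ell-Y]$. We have
$$\int_{s_0}^s\frac{t\,dt}{\|t\|^3}\le C\Big(\frac1Y+\frac s{\|s\|^2}\Big),\qquad\int_{s_0}^s\frac{t\,dt}{\|t\|^2}\le\frac{Cs}Y .$$
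Hence the variational equations and Gronwall's inequality give, in turn,
$$|\delta\tilde v(s)-\delta\tilde v(s_0)|\le CB\,(Y^{-1}+s\|s\|^{-2}),$$
$$\delta\theta(s)=\delta\theta(s_0)+(s-s_0)\,dA_0(\tilde v(s_0))\,\delta\tilde v(s_0)+O(Bs/Y).$$
The second relation gives $B\le C+CB/Y$, so $B\le C$. At $s=\ell-Y$ we obtain $\delta v=O(\ell/Y^2)$ and $\delta\theta=-(\ell-s_0)\delta p/(3p^2)+O(\ell/Y)$. Now apply (16) and (17). ∎

For fixed $Y$ and $\varepsilon\to0$, the passage from $\Sigma^-$ to $\Sigma^+$ converges in $C^1$ to $\sigma\times\mathrm{id}$. By (16) and (17), a bounded vector in the coordinates of $\Sigma^+$ has $\delta v=O(1)$, $\delta\theta=O(Y)$ and $\delta p=\delta p_+ +O(1/Y)$, so Lemma 10 applies to it. We let $Y=Y(\varepsilon)$ tend to infinity sufficiently slowly. The return map $F_\varepsilon$ of $\Sigma^-$ then satisfies, uniformly on compact subsets of $D_0\times\mathbb T\times\mathbb R^3$,
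$$(x,\bar x)\circ F_\varepsilon\to(x_+,\bar x),\qquad\frac{d(\tau\circ F_\varepsilon)}\ell\to-\frac{dp_+}{3p_+^2},\qquad\frac{d((x,\bar x)\circ F_\varepsilon)}\ell\to0. \tag{18}$$

The *Hill chain* is the Markov chain $x_{j+1}=x_+(x_j,\tau_j)$, where the $\tau_j$ are independent and uniform on $\mathbb T$. Let $D_1=\{x\in\mathcal C:pd^2>2C_0\}$. From the first index with $x_j\notin D_1$ onwards, we replace $(x_j,\tau_j)$ by an isolated cemetery point. We do this both for the chain and for true orbits.

**Proposition 11.** *Fix initial data of the first body with $|Z_1-Z_*|\le\varepsilon$. Let $\lambda_2$ be uniform, and let $x$ be independent of it, with a fixed density on $D_1$. Then for each $n$, the coordinates $(x_j,\tau_j)_{j\le n}$ of the successive intersections with $\Sigma^-$ converge in law, as $\varepsilon\to0$, to the Hill chain with this initial density. The convergence is uniform in the mass ratio and in the data of the first body.*

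**Proof.** It suffices to consider sequences $\varepsilon\to0$ along which $m_1/\mu$ and $(Z_1-Z_*)/\varepsilon$ converge. Call a sequence of curves $\tau\mapsto(x_\varepsilon(\tau),\tau,\bar x_\varepsilon(\tau))$, $0\le\tau\le2\pi$, *flat at* $x$ if $(x_\varepsilon,\bar x_\varepsilon)$ converges in $C^1$ to a constant $(x,\bar x)$. We claim that for almost every $x$, and every sequence flat at $x$, the conclusion holds when the starting point has uniform $\tau$ on the curve and the chain starts at $x$.

For $n=0$ this is true off the null set $\partial D_1$. Assume it for $n-1$. By (15) and the invariance of $dV\,d\tau$, almost every $x\in D_1$ has the following property. For almost every $\tau$ we have $\partial_\tau p_+\ne0$, and $x_+(x,\tau)$ satisfies the inductive claim.

Cut a curve flat at such an $x$ at the points where $\tau\circ F_\varepsilon\in2\pi\mathbb Z$, and consider the piece containing such a $\tau$. By (18) its length tends to zero, and its image is flat at $x_+(x,\tau)$. Also by (18), its normalized length is carried to a density which tends uniformly to $1/2\pi$. Hence the conditional law on this piece converges to the required one. Dominated convergence in $\tau$ proves the claim.

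For the initial distribution we may assume, by approximation in $L^1$, that the density is continuous with compact support. Fix $z$ and $\lambda_2-\lambda_1=\phi\in(0,2\pi)$, and let $p$ vary. Lemma 10 applies with $\ell-s_0=\phi/\varepsilon$. The same cutting divides the image of this line into flat curves with asymptotically uniform densities, and the claim applies to them. ∎

## 6. Averaging and the limit diffusion

Unfolding the average as in Lemma 4 gives
$$\Big\langle\int\nabla_z\frac1{|\rho^0|}\,d\theta\Big\rangle=\frac{\nabla_zw}{3\pi p},\qquad w(\xi)=-\int_0^{2\pi}\log(1+\xi\cdot\hat u)\,\frac{d\theta}{|Q'|}.$$
Thus the secular field $\langle X\rangle$ preserves $p$ and $dV$, and moves $\xi$ along the level curves of $w$. We call $w$ the normalized secular energy.

**Lemma 12.** *The function $w$ is continuous on the closed unit disc, and analytic with positive definite Hessian inside it. As $|\xi|\to1$, we have $\nabla w/|\nabla w|-\xi\to0$. The minimum of $w$ is attained at an interior point $\xi^c$, with $\xi_2^c=0$ and $\xi^c_1>-2e/(1+e^2)$.*

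**Proof.** The first assertion is clear from the formula. As $\xi$ tends to a boundary point $\xi^0$, the measure $d\theta/(|Q'|(1+\xi\cdot\hat u))$ has mass tending to infinity, and it concentrates where $\hat u=-\xi^0$. This gives the limit of the direction of $\nabla w$, and shows that the minimum is interior. By symmetry $\xi_2^c=0$.

At $\xi=(-2e/(1+e^2),0)$ we have $1+\xi\cdot\hat u=b^2r_1/((1+e^2)r_2)$, so
$$\frac{\partial w}{\partial\xi_1}=-\frac{1+e^2}{b^2}\int_0^{2\pi}\frac{(\cos E+e)\,r_1}{\sqrt{r_1r_2}}\,dE=-\frac{e(1+e^2)}{b^2}\int_0^{2\pi}\frac{\sin^2E}{\sqrt{r_1r_2}}\,dE<0 .$$
Convexity completes the proof. ∎

Let $w_-=w(\xi^c)$, and let $w_+$ be the minimum of $w$ on the unit circle. The levels in $(w_-,w_+)$ are closed convex curves. The levels above $w_+$ consist of arcs which end tangentially on the circle. Put
$$s=\log p,\qquad\Pi=(s,w),\qquad\mathcal A=\mathbb R\times(w_-,w_+).$$
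Integrating over a level curve in the plane $p=1$, with $dl$ the arc length in $\xi$, we define
$$J(w)=\oint\frac{dl}{|\nabla w|},\qquad A(w)=\oint\big\langle(D\Pi\,X)\otimes(D\Pi\,X)\big\rangle\frac{dl}{|\nabla w|}.$$
The generator of our diffusion is
$$\mathcal LF=\frac1{2p^4J(w)}\operatorname{div}_{s,w}\big(p^{-2}A(w)\nabla_{s,w}F\big). \tag{19}$$

**Lemma 13.** *The matrix $A$ is analytic on $[w_-,w_+)$ and positive definite on $(w_-,w_+)$. At $w_-$ the entry $A_{12}$ vanishes, and $A_{22}$ has a simple zero.*

**Proof.** Analyticity at $w_-$ follows from the Morse lemma. Suppose that $(c_1,c_2)$ is in the kernel of $A(w)$. Then $c_1ds+c_2dw$ annihilates $X$ on the whole level curve. By Lemma 12, the curve contains a point with $\xi_1=\xi_1^c$ and $\partial w/\partial\xi_2\ne0$. Proposition 9 applies at this point. The covector $\nu_0$ has no $d\xi_2$ component and is not proportional to $dp$. Hence $c_2=0$, and then $c_1=0$.

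At $\xi^c$ we have $dw=0$, so $A_{12}$ and $A_{22}$ vanish at $w_-$. Proposition 9 shows that $d\xi_2\cdot X\not\equiv0$ at $\xi^c$. Since the Hessian of $w$ is invertible, $A_{22}\asymp w-w_-$ near $w_-$. ∎

We average by means of perturbed test functions [16].

**Lemma 14.** *For $F\in C_c^\infty(\mathcal A)$ there is an $f_1\in C_c^\infty(\mathcal C)$ such that*
$$(\mathcal P_\kappa-1)(F\circ\Pi+\kappa f_1)=\kappa^2(\mathcal LF)\circ\Pi+O(\kappa^3).$$
*The same holds for $\mathcal P^*_\kappa$, with $f_1\circ\iota$ in place of $f_1$.*

**Proof.** Let $f=F\circ\Pi$. Since $\langle X\rangle\cdot\nabla f=0$, formula (10) gives $(\mathcal P_\kappa-1)f=\kappa^2\mathcal Bf+O(\kappa^3)$, where
$$\mathcal Bf=\langle X_2\rangle\cdot\nabla f+\tfrac12\langle D^2f(X,X)\rangle .$$
Let $\mathcal L_0F$ be the time average of $\mathcal Bf$ over the closed orbits of $\langle X\rangle$. This is also its conditional mean with respect to $dV$, given $\Pi$. The operator $\mathcal L_0$ annihilates constants, and it has the same principal part as $\mathcal L$, because $X$ is homogeneous of degree $-2$. By (11) and $\Pi\circ\iota=\Pi$, it is symmetric with respect to $\Pi_*dV$, which is a multiple of $p^4J\,ds\,dw$. These properties force $\mathcal L_0=\mathcal L$.

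The right side of $\langle X\rangle\cdot\nabla f_1=(\mathcal LF)\circ\Pi-\mathcal Bf$ now has zero mean on each closed orbit. So this equation has a smooth solution with compact support, which is the required $f_1$. The last assertion follows from (11). ∎

**Theorem 15.** *Let $U$ be a smooth domain with compact closure in $\mathcal A$. Take initial data as in Proposition 11, with $x/R$ having a fixed density on $\Pi^{-1}(U)$. Let $x_0$ be the initial value of $x$, and let $x_n$ be its value at the opposition which follows the $n$-th conjunction. As $\mu\to0$ and then $R\to\infty$, the process*
$$t\mapsto\Pi\big(x_{\lfloor R^6t\rfloor}/R\big),$$
*stopped when it leaves $U$, converges in law on bounded time intervals to the diffusion with generator (19), stopped in the same way.*

**Proof.** By Lemma 10, the values at oppositions differ by $o(1)$ from the coordinates on $\Sigma^-$. The laws of the chain are absolutely continuous, so they do not charge $\partial U$. By Proposition 11, the first limit is the stopped chain with operator $\mathcal P_\kappa$, where $\kappa=R^{-3}$.

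Run this chain in a slightly larger domain. Apply Lemma 14 to functions which agree with $s$ and $w$ there. It writes the process as the sum of a martingale with increments $O(\kappa)$, a drift of $O(\kappa^2)$ per step, and an error $O(\kappa)$. So the family is tight, with continuous limits. By Lemma 14 again, every limit solves the martingale problem for $\mathcal L$ up to its exit from a neighbourhood of $\overline U$. For an elliptic operator with smooth coefficients, this stopped problem has a unique solution [19]. For this solution the exit time from $U$ is almost surely a continuous function of the path, so the stopped processes converge. ∎

## 7. Collisions and Main Result

Theorem 15 does not reach the region where the ellipses are almost tangent, and we treat this region now. Fix $0<r\le1$, and take $M$ so large that
$$D=\{x\in\mathcal C:\ d>r/8,\ p>M\}\subset D_1 .$$
For $x\in D$, let $g(x)$ be the probability that the Hill chain either stays in $D$ forever, or leaves it at a point with $d>r/8$. Put $g=1$ on the rest of $\{x\in\mathcal C:d>r/8\}$, and $g=0$ elsewhere in $\{p>0\}$. Then $g=\mathcal P_1g$ on $D$.

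**Proposition 16.** *The functions $g_R(x)=g(Rx)$ tend to zero in $L^1_{\rm loc}(\mathcal C)$ as $R\to\infty$.*

**Proof.** Since $0\le g_R\le1$, it is enough to show that every weak-$*$ limit $g_\infty$ is zero. The set of such limits is invariant under dilations. Put $\kappa=R^{-3}$ and $d_0=r\kappa^{1/3}/8$. Write $\Delta f=f(x_+)-f(x)$ for the increment under $\sigma_\kappa$.

*Step 1: an energy estimate.* Let $\chi=\varphi(p)^2$, where $\varphi\ge0$ is smooth, supported in $(\frac13,3)$, and equal to 1 near $[1,2]$. Consider
$$\mathcal E=\iint\chi\,(\Delta g_R)^2\,dV\,d\tau ,$$
where the integral is taken over $d>d_0/2$. For large $R$, Lemmas 7 and 8 apply on this set, and the steps are much shorter than $d_0$. Since $g_R$ vanishes for $d\le d_0$, changing variables by $\sigma_\kappa$ produces no boundary terms.

On the support of $\chi$ we have $g_R\langle\Delta g_R\rangle=0$. Therefore $\mathcal E=\iint\chi\,\Delta(g_R^2)$. Invariance of the measure then gives
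$$2\mathcal E=\int g_R^2\,(\mathcal P_\kappa^*\chi-\mathcal P_\kappa\chi)\,dV-\iint\Delta\chi\,\Delta(g_R^2)\,dV\,d\tau .$$
By Lemma 8 the first term is $O(\kappa^3d_0^{-5/2})=o(\kappa^2)$. The same lemma gives $\iint(\Delta\varphi)^2\le C\kappa^2$, since $d^{-1/2}$ is integrable. Moreover
$$|\Delta\chi\,\Delta(g_R^2)|\le4\varphi\,|\Delta g_R|\,|\Delta\varphi|+(\Delta\varphi)^2 .$$
Thus $\mathcal E\le C\kappa\sqrt{\mathcal E}+C\kappa^2$, that is,
$$\mathcal E\le C\kappa^2. \tag{20}$$

*Step 2: the equation in the interior.* For $f\in C_c^\infty(\mathcal C)$ and large $R$ we have $\int g_R(\mathcal P_\kappa^*-1)f\,dV=0$. Dividing by $\kappa$ gives $\langle X\rangle\cdot\nabla g_\infty=0$. So $g_\infty$ is constant on almost every secular orbit. In particular $g_\infty=G\circ\Pi$ where $w<w_+$. Using the test functions of Lemma 14 and dividing by $\kappa^2$, we get $\mathcal LG=0$ in the sense of distributions. By Lemma 13 and elliptic regularity, $G$ is smooth.

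*Step 3: the boundary condition.* By Lemma 5(ii), we can cover $\partial\mathcal C\cap\{1\le p\le2\}$ by finitely many open sets $U_i$, and choose intervals of phases $T_i$, with the following properties. On $U_i\times T_i$ the distance $m$ is bounded below, and $X$ is uniformly transversal to $\partial\mathcal C$.

On these sets $\sigma_\kappa=\mathrm{id}+\kappa W_1+O(\kappa^2)$. By (20), the functions $\Delta g_R/\kappa$ are bounded in $L^2(U_i\times T_i)$; they vanish outside the domain of integration of $\mathcal E$. As distributions they converge to $X\cdot\nabla g_\infty$. Hence for some $\tau\in T_i$ the field $X^i=X(\cdot,\tau)$ satisfies
$$\|X^i\cdot\nabla g_\infty\|_{L^2(U_i)}\le C,$$
with $C$ independent of the limit $g_\infty$.

The function $g_\infty$ vanishes outside $\mathcal C$. By the Cauchy–Schwarz inequality, at distance at most $\delta$ from $\partial\mathcal C$ its square is bounded by $C\delta$ times the integral of $|X^i\cdot\nabla g_\infty|^2$ along the orbit of $X^i$. By Lemma 12, the level surfaces of $w$ near $\partial\mathcal C$ are uniformly transversal to $X^i$. Integrating over such a surface, we obtain
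$$\int_1^2\!\!\int_\Gamma g_\infty^2\,dl\,dp\le C\delta. \tag{21}$$
This holds for almost every level of $w$, and for every arc $\Gamma$ of that level lying within a small distance $\delta$ of the unit circle.

An arc of a level above $w_+$ ends tangentially on the circle. Its end piece of length $l$ therefore lies within $o(l)$ of the circle. Since $g_\infty$ is constant along the arc, (21) shows that $g_\infty=0$ almost everywhere on $\{w>w_+\}$.

Next let $\eta>0$, and fix a sufficiently small length $l$. By Lemma 12, every closed level near enough to $w_+$ contains an arc of length $l$ within $\eta l$ of the circle. On such levels (21) gives $\int_1^2G^2\,dp\le C\eta$. The same estimate applies to all dilations of $g_\infty$. Hence
$$\widetilde G(s,w)=\int_s^{s+\log2}G(s',w)\,ds'$$
tends to zero as $w\uparrow w_+$, uniformly in $s$.

*Step 4: the maximum principle.* The coefficients of $\widetilde{\mathcal L}=2Jp^6\mathcal L$ do not depend on $s$. So $\widetilde G$ is a bounded nonnegative solution of $\widetilde{\mathcal L}\widetilde G=0$. Fix $w_1\in(w_-,w_+)$. By Lemma 13, for $w\le w_1$ we have $|\widetilde{\mathcal L}\sqrt{1+s^2}|\le C_1$, and $A_{12}/A_{22}$ is continuous on $[w_-,w_1]$. Define $H$ and $F$ by
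$$H'-2\frac{A_{12}}{A_{22}}H=-C_1-1,\qquad H(w_-)=-1,\qquad F'=\frac H{A_{22}} .$$
Then $\widetilde{\mathcal L}F=(A_{22}F')'-2A_{12}F'=-C_1-1$. Since $A_{22}$ has a simple zero, $F\to+\infty$ as $w\downarrow w_-$.

The function $\Phi=F(w)+\sqrt{1+s^2}$ satisfies $\widetilde{\mathcal L}\Phi\le-1$. It tends to $+\infty$ as $w\downarrow w_-$ and as $|s|\to\infty$. For $\eta>0$, the function $\widetilde G-\eta\Phi$ therefore attains its maximum over $\{w\le w_1\}$, and it can do so only on $w=w_1$. Letting $\eta\to0$ gives
$$\sup_{w\le w_1}\widetilde G\le\sup_{w=w_1}\widetilde G .$$
Letting $w_1\uparrow w_+$ gives $\widetilde G=0$. Hence $g_\infty=0$. ∎

We can now prove the uniform version of Theorem 1.

**Theorem 17.** *Let $e\in(0,1)$ and $r,\delta>0$. There is an $R_0$ such that for each $R\ge R_0$ there are $T,\mu_0>0$ with the following property. Let $m_1,m_2\ge0$ with $0<\mu=m_1+m_2<\mu_0$, and fix initial data of the first body with $|Z_1-Z_*|\le\mu^{1/3}$. Let $\mathcal N$ be the set of initial conditions of the second body for which its osculating ellipse is direct, is disjoint from that of the first body, and has $|a_2-a_1|\le R\mu^{1/3}$. Then, outside a subset of $\mathcal N$ of relative Lebesgue measure at most $\delta$, the solution of (1) satisfies*
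$$|q_2(t)-q_1(t)|<r\mu^{1/3}\quad\text{for some }0\le t\le T\mu^{-1/3}.$$

**Proof.** We may assume $r\le1$. The Poincaré elements are canonical. So as $\mu\to0$, the distribution of $x/R$ on the outer half of $\mathcal N$ converges in total variation to the uniform distribution on $\mathcal C\cap\{p\le\frac12\}$. The inner half is treated in the same way, by Section 2.2.

Call $(x,\tau)\in D\times\mathbb T$ a *hit* if the corresponding solution of (5) has $\min|\rho|<r$. The set of hits is open. Let $\pi(x)$ be the probability of a hit from $x$.

Suppose that $x\in D$ lies in the layer $d\le r/4$. Choose $\theta_1$ with $N(\theta_1,x)=d$, and a phase for which $\rho^0(\theta_1)$ is normal to the ellipse. For all phases within $cr/p$ of this one we have $|\rho^0(\theta_1)|\le r/2$. By Lemma 7 they are hits, so $\pi(x)\ge cr/p$. Together with (12), this gives
$$\langle|x_+-x|\rangle\le CM^{-1/2}r^{-3/2}\,\pi(x).$$

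Run the chain until it has a hit or leaves $D$. The expected sum of the $\pi(x_j)$ equals the probability of a hit, so it is at most one. Hence the expected total length of the steps made from the layer is at most $CM^{-1/2}r^{-3/2}$. On the other hand, a path from $d>r/4$ to $d\le r/8$ makes steps from the layer of total length at least $cr$. By Markov's inequality, for $x\in D$ with $d>r/4$,
$$\mathbb P_x(\text{no hit})\le g(x)+CM^{-1/2}r^{-5/2}. \tag{22}$$

We now choose the parameters in order. First take $M$ so that the last term of (22) is below $\delta/5$. By Proposition 16, take $R_0$ so that for $R\ge R_0$ the chain, with our initial distribution, has a hit with probability greater than $1-2\delta/5$. Given $R$, choose $n$ and an open set $\mathcal H$, with compact closure in the set of hits, such that the chain visits $\mathcal H$ within $n$ steps with probability greater than $1-3\delta/5$.

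This event is open. By Proposition 11, for small $\mu$ the true orbit crosses $\Sigma^-$ in $\mathcal H$ within $n$ returns with probability greater than $1-\delta$. On the compact closure of $\mathcal H$, the following passage converges uniformly to the solution of (5), so it has $\min|\rho_\varepsilon|<r$. By Lemma 10 the total time is $O(n/\varepsilon)$, which determines $T$. ∎

## 8. Concluding remarks, future work

We have shown that near a small eccentric planet, drift across the barrier of the circular problem is the typical behaviour, and that it ends in collision. The eccentricity enters through Proposition 9. As $e\to0$ the complex collision with the Sun moves to infinity, and at $e=0$ the Jacobi integral makes the matrix $A$ degenerate.

Our argument gives no value for $\mu_0$. A quantitative form of Proposition 11 should allow $R$ to be a small negative power of $\mu$. Theorem 15 suggests that $T$ is then of order $R^5$. The opposite regime, in which $\mu$ is fixed and $e\to0$, would require control of Lebesgue measure over arbitrarily many returns of a fixed chaotic map, and our method does not provide it. The spatial problem, in which nearby ellipses can be linked, is also left open.
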